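\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Nil}{\mathcal Nil}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Detection numbers and regularity]{Central detection numbers and strong regularity in group cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

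\begin{abstract}
Let $G$ be a finite group with $p$--Sylow subgroup $P$. The invariants $d_0(G)$ and $d_1(G)$ of Henn, Lannes, and Schwartz measure how much of the cohomology of centralizers is needed to detect, and to reconstruct, the mod $p$ cohomology of $G$. They begin a sequence $d_s(G)$, $s \geq 0$. Kuhn showed that $d_0(G)=e(P)$ and $d_1(G)=e(P)+h(P)$ when all elements of order $p$ in $P$ are central, where $e(P)$ and $h(P)$ are read off from restriction to the center. He later showed that $d_0(G) \leq e(P)$ in general.

We give a formula for $d_s(G)$ valid for all $G$ and $s$. We deduce that $d_1(G) \leq e(P)+h(P)$ for every finite group, and that equality holds only in Kuhn's case. The same is true of every $d_s$, with an explicit $h_s(P)$ in place of $h(P)$. In particular, $d_1(G) < 3n$ if $P \neq 1$ has a faithful complex representation of dimension $n$.

We also compute the local cohomology groups $H^{i,-i}_{\m}(H^*(G))$ from the elementary abelian subgroups of $G$. The answer shows that Benson's Strong Regularity Conjecture is false at every prime. The smallest counterexamples have order 256.
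\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, groups are finite, and cohomology has coefficients in $\F_p$. Quillen \cite{quillen} recovered $H^*(G)$, up to nilpotence, from the elementary abelian $p$--subgroups $V$ of $G$. Henn, Lannes, and Schwartz \cite{hls} recovered the rest by using the maps
$$ H^*(G) \ra \prod_V H^*(V) \otimes H^{\leq d}(C_G(V)).$$
This map is monic once $d$ reaches a number $d_0(G)$. Its image is exactly the algebra of compatible families once $d$ reaches a number $d_1(G)$. The upper bounds for these numbers in \cite{hls} are quadratic in the dimension of a faithful representation of a $p$--Sylow subgroup $P$.

Kuhn \cite{k1} found that the restriction of cohomology to the center is what governs them. Call a group \emph{$p$--central} if its elements of order $p$ are all central. The main theorem of \cite{k1} says that, if $P$ is $p$--central, then
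$$ d_0(G) = e(P) \quad \text{and} \quad d_1(G) = e(P)+h(P),$$
where $e(P)$ and $h(P)$ are simple invariants of this restriction. For general $G$, that paper gives a formula for $d_0(G)$, and an upper bound conditional on Benson's conjectures about the regularity of $H^*(G)$ \cite{b2}. Symonds \cite{symonds} then proved the Regularity Conjecture, and Kuhn \cite{k2} deduced that $d_0(G) \leq e(P)$ always. Further work on $d_0$ is due to Totaro \cite{totaro} and Heard \cite{heard}. For $d_1$, the question of a general formula was left open in \cite{k1}, and we know of no general bound beyond that of \cite{hls}.

Our main theorem extends Kuhn's to all finite groups, and includes its converse: $d_1(G) \leq e(P)+h(P)$, with equality if and only if $P$ is $p$--central. We prove this together with the corresponding statement for $d_0$ and for the higher invariants $d_s$. The idea is to replace the central essential cohomology of \cite{k1} by a cochain complex in which it is the bottom cohomology group, and to replace comodule primitives by their derived functors. Symonds' theorem then controls all the cohomology groups of the complex.

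A second complex, built from transfers, settles the strong form of Benson's conjecture, which is the form used in \cite{k1}. It is known to hold when depth and dimension differ by at most 2 \cite{b2}, and for groups of order less than 256 \cite{green}. It is recorded as open in \cite{gk,cameron}. We determine exactly which groups satisfy it. Among those that do not are $SL_4(\F_4)$ and a group of order 256, one of the two orders at which \cite[\S 8.3]{k1} suggested looking.

\section{Main results}

\subsection{Invariants of restriction to the center} \label{type subsection}

Let $C(G)$ be the largest central elementary abelian $p$--subgroup of $G$. Write $c(G)$ for its rank and $r(G)$ for the $p$--rank of $G$. The letters $U$ and $V$ will denote elementary abelian $p$--groups, possibly trivial.

Put $C=C(G)$ and $c=c(G)$. By \cite{bh} and \cite[\S 6]{k1}, $H^1(C)$ has a basis $x_1,\dots,x_c$, with Bocksteins $y_1,\dots,y_c$, for which the image of $H^*(G) \ra H^*(C)$ is
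\begin{equation} \label{K form}
K = \begin{cases}
\F_2[x_1^{2^{j_1}},\dots,x_c^{2^{j_c}}] & \text{if } p=2,\\
\F_p[y_1^{p^{j_1}},\dots,y_b^{p^{j_b}},y_{b+1},\dots,y_c] \otimes \Lambda(x_{b+1},\dots,x_c) & \text{if $p$ is odd},
\end{cases}
\end{equation}
with $j_1 \geq j_2 \geq \cdots$. The \emph{type} $[a_1,\dots,a_c]$ of $G$ is $[2^{j_1},\dots,2^{j_c}]$ in the first case, and $[2p^{j_1},\dots,2p^{j_b},1,\dots,1]$ in the second. Let $a(G)=a_1$ if $c>0$ and $a_1>1$, and let $a(G)=0$ otherwise. Kuhn's invariants are
$$ e(G) = \sum_{i=1}^c (a_i-1), \qquad
h(G) = \begin{cases} 0 & \text{if } a(G)=0, \\ 1 & \text{if } a(G)=2, \\ a(G)/p & \text{if } a(G)>2. \end{cases}$$
We extend the second to a sequence by setting
$$ h_{2k}(G) = k\,a(G), \qquad h_{2k+1}(G) = k\,a(G)+h(G).$$
Thus $h_0=0$ and $h_1=h$, and $h_s = sh$ when $p=2$. Note that $h_s(G)$ is a nondecreasing function of both $s$ and $a(G)$.

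\subsection{The main theorem}

Let $\U$ be the category of unstable modules over the Steenrod algebra, and let $\Nil_d$ be the smallest localizing subcategory containing all $d$--fold suspensions. For $M \in \U$ and $s \geq 0$, let $d_s(M)$ be the least $d \geq -1$ such that
$$ \Ext^t_{\U}(N,M)=0 \quad \text{for all } t \leq s \text{ and all } N \in \Nil_{d+1},$$
or $\infty$ if there is none. Put $d_s(G)=d_s(H^*(G))$. For $s=0,1$ these are the invariants of \cite{hls}; see \cite[Def.~3.11]{k1}.

\begin{thm} \label{main thm}
Let $G$ be a finite group with $p$--Sylow subgroup $P$, and let $s \geq 0$. Then
$$ d_s(G) \leq e(P)+h_s(P),$$
and equality holds if and only if $P$ is $p$--central.
\end{thm}

The equality for $p$--central $P$ and $s \leq 1$ is \cite[Thm.~2.9]{k1}, and the inequality for $s=0$ is \cite[Thm.~1.7]{k2}. When $P$ is not $p$--central, the theorem gives the bound $e(P)+h_s(P)-1$. This is attained for $s=0,1$ by the semidihedral group of order 16 (Example~\ref{SD ex}).

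\begin{cor} \label{rep cor}
If $P$ has a faithful complex representation of dimension $n$, then $d_s(G) \leq (s+2)n-c(P)$. In particular, $d_1(G) \leq 3n-c(P)$.
\end{cor}

Equality holds for $Q_8$, for all $s$. For linear bounds on $d_0$, see \cite{k2,totaro}.

\subsection{A formula for $d_s(G)$} \label{formula subsection}

Let $X_k$ be the $G$--set of $k$--tuples of pairwise commuting, noncentral elements of order $p$ in $G$. Repetitions are allowed, $G$ acts by conjugation, and $X_0$ is a point. The alternating sums of the maps induced by deleting one entry make the Borel cohomology groups $D^k=H^*_G(X_k)$ into a cochain complex
$$ D(G): \quad H^*(G) \ra H^*_G(X_1) \ra H^*_G(X_2) \ra \cdots.$$
This is a version, relative to the center, of the centralizer decomposition of Jackowski and McClure \cite{jm}; see also \cite{henn}. Write $\HH^j$ for its $j$th cohomology module. Then $\HH^0$ is the central essential cohomology $Cess^*(G)$ of \cite{k1}.

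Since $C$ acts trivially on each $X_k$, multiplication $C \times G \ra G$ makes $D(G)$ a complex of unstable $H^*(C)$--comodules. For such a complex $M$, let $\Cotor^{t,n}(M)$ denote the part of $\Cotor^t_{H^*(C)}(\F_p,M)$ of internal degree $n$. Define
$$ e_s(G) = \sup \big( \{ n \mid \Cotor^{t,n}(D(G)) \neq 0 \text{ for some } t \leq s\} \cup \{-1\} \big).$$
As $\Cotor^0$ is the functor of primitives, $e_0(G)$ is the number $e''(G)$ of \cite{k1}. The case $s=0$ of the next theorem is thus \cite[Thm.~2.14]{k1}.

\begin{thm} \label{formula thm}
For all $G$ and $s$, \ $d_s(G) = \max_{V \leq G} e_s(C_G(V))$.
\end{thm}

A \emph{Duflot subalgebra} is a subalgebra $A \subseteq H^*(G)$ mapping isomorphically onto $K$; one exists because $K$ is free. Write $Q_AM = M \otimes_A \F_p$. Let $e'(G)$ be the top degree of $Q_ACess^*(G)$, or $-\infty$ if this is zero.

\begin{thm} \label{es thm}
{\bf (a)} If $G$ is $p$--central, then $e_s(G)=e(G)+h_s(G)$.

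\noindent{\bf (b)} Otherwise $e_s(G)<e(G)+h_s(G)$, and $e_1(G) \leq \max\{e'(G)+h(G),\ e(G)-1\}$.
\end{thm}

The centralizer of a maximal $V$ is $p$--central, so these two theorems give bounds on both sides.

\begin{cor}
$\displaystyle \max_{V \text{ maximal}} (e+h_s)(C_G(V)) \leq d_s(G) \leq \max_{V \leq G}\, (e+h_s)(C_G(V)).$
\end{cor}

To get from here to Theorem~\ref{main thm}, we compare a $p$--group with its subgroups.

\begin{thm} \label{monotone thm}
Let $Q$ be a subgroup of a $p$--group $P$. Then $e(Q) \leq e(P)$ and $a(Q) \leq a(P)$. If $e(Q)=e(P)$, then $C(Q) \leq C(P)$.
\end{thm}

The first inequality is \cite[Thm.~1.6]{k2}. We give a short proof that also yields the other two assertions.

\subsection{The Strong Regularity Conjecture}

Let $H^{q,n}_{\m}$ denote the degree $n$ part of the $q$th local cohomology with respect to the ideal of positive degree elements. Symonds' theorem says that $H^{q,n}_{\m}(H^*(G))=0$ when $q+n>0$. The Strong Regularity Conjecture (\cite{b2}, in the form stated in \cite[Conj.~8.12]{k1}) asserts in addition that
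$$ H^{i,-i}_{\m}(H^*(G))=0 \quad \text{for } i<r(G).$$
Symonds' work shows that this can fail only when $i$ is the rank of a maximal elementary abelian subgroup; see \cite{cameron}.

For $i \geq 1$, let $\Gamma_i(G)$ be the graph whose vertices are the conjugacy classes of elementary abelian $p$--subgroups of rank $i$. Two classes are joined if they have representatives meeting in a subgroup of rank $i-1$. Call a component \emph{closed} if each of its vertices is a class of \emph{maximal} elementary abelian $p$--subgroups.

\begin{thm} \label{diagonal thm}
The dimension of $H^{i,-i}_{\m}(H^*(G))$ is the number of closed components of $\Gamma_i(G)$.
\end{thm}

When $i=r(G)$, the graph is the analogue of that of Hochster and Huneke \cite{hh}.

\begin{cor} \label{counter cor}
For every prime $p$, the Strong Regularity Conjecture fails for a group of order $p^8$. It also fails for $SL_n(\F_{p^f})$ whenever $n \geq 4$ and $f \geq 2$.
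\end{cor}

By Green's theorem \cite[Thm.~1.4]{green}, no counterexample has order less than $2^8$.

\subsection{Organization of the paper}

In \S\ref{U section} we compute $d_s$ of a complex of comodules. The comodules that occur for a group are analyzed in \S\ref{comodule section}, and Theorems~\ref{formula thm} and~\ref{es thm} are proved in \S\ref{complex section}. Theorems~\ref{monotone thm} and~\ref{main thm} follow in \S\ref{p group section}. Theorem~\ref{diagonal thm} is proved in \S\ref{regularity section}, which is independent of the preceding four sections. The counterexamples are in \S\ref{ex section}. Numbered references to \cite{k1,k2} are to the arXiv versions.

\section{The invariants $d_s$} \label{U section}

\subsection{Background}

Lannes' functor $T_V$, the left adjoint of $H^*(V) \otimes -$ on $\U$, is exact \cite{lannes}. We use the following facts.

\begin{itemize}
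\item[(U1)] $N \in \Nil_{d+1}$ if and only if $T_VN$ vanishes in degrees $\leq d$ for all $V$ \cite{hls,schwartz}. Also $d_0(T_VM)=d_0(M)$ \cite[Prop.~3.12]{k1}.
\item[(U2)] The injectives of $\U$ are the summands of direct sums of modules $H^*(U) \otimes J(n)$, where $J(n)$ is a Brown--Gitler module \cite{ls}. As $T_V$ sends such a module to a sum of copies of itself, $T_V$ preserves injectives.
\item[(U3)] For a finite $G$--set $X$, there is a natural isomorphism
$$T_VH^*_G(X) \simeq \prod_{\rho} H^*_{C_G(\rho)}(X^{\rho}),$$
with $\rho$ running over the conjugacy classes of homomorphisms $V \ra G$. It is adjoint to the maps induced by $V \times C_G(\rho) \ra G$. This is due to Lannes; see \cite{hls,henn}.
\item[(U4)] If $M$ is a finitely generated $H^*(G)$--module whose structure map is in $\U$, then $d_0(M)<\infty$ \cite{henn}; see \cite[Prop.~3.10]{k1}.
\end{itemize}

\begin{lem} \label{vanishing lem}
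If $M \in \U$ vanishes above degree $d$ and $N \in \Nil_{d+1}$, then $\Ext^t_{\U}(N,H^*(V) \otimes M)=0$ for all $t$.
\end{lem}

\begin{proof}
Both adjoint functors are exact, so this group is $\Ext^t_{\U}(T_VN,M)$. By (U1), $T_VN$ has a resolution by free unstable modules on generators of degree greater than $d$, and these admit no nonzero maps to $M$.
\end{proof}

\begin{lem} \label{centralizer lem}
$d_s(C_G(V)) \leq d_s(G) \leq d_s(P)$, where $P$ is a $p$--Sylow subgroup.
\end{lem}

\begin{proof}
In $\U$, $H^*(G)$ is a summand of $H^*(P)$, and $H^*(C_G(V))$ is a summand of $T_VH^*(G)$. So it suffices to show that $d_s(M) \leq d$ implies $d_s(T_VM) \leq d$.

Let $E^{\bullet}$ be a minimal injective resolution of $M$, with cocycles $Z^t \subseteq E^t$. We claim that $d_0(E^t) \leq d$ for $t \leq s$. Suppose that $t=0$, or that the claim holds for $t-1$. Then $\Hom(N,Z^t)=\Ext^t(N,M)=0$ for all $N \in \Nil_{d+1}$. As $E^t$ is an essential extension of $Z^t$, the claim holds for $t$.

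By (U1) and (U2), $T_VE^{\bullet}$ is an injective resolution of $T_VM$ with the same property. Thus $d_s(T_VM) \leq d$.
\end{proof}

\subsection{Complexes of comodules}

All complexes in this subsection are cochain complexes concentrated in nonnegative degrees. The definition of $d_s$ applies to a complex in $\U$ if we read $\Ext$ as hyperext. The next proposition extends \cite[Lem.~2.11]{k2}, which treats $d_0$ of a single comodule.

\begin{prop} \label{cotor prop}
Let $C$ be elementary abelian, and let $M$ be a complex of unstable $H^*(C)$--comodules. Suppose that
$$ m = \sup\big(\{ n \mid \Cotor^{t,n}(M) \neq 0 \text{ for some } t \leq s \} \cup \{-1\}\big)$$
is finite. Then $d_s(M)=m$.
\end{prop}

\begin{proof}
Write $H=H^*(C)$. The cobar complex $\Omega$, with $\Omega^t=\bigoplus_{k+j=t}H^{\otimes k} \otimes M^j$, computes $\Cotor(M)$. The cobar resolution $F^0=H \otimes \Omega$ is a complex in $\U$ quasi-isomorphic to $M$. Its differential is $1 \otimes d_{\Omega}$ plus terms that raise the internal degree of the factor $\Omega$.

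Let $F^n \subseteq F^0$ be the tensor product of $H$ with the part of $\Omega$ of internal degree at least $n$. This is a subcomplex in $\U$ that vanishes in internal degrees below $n$, and
$$ H^t(F^n/F^{n+1}) = H \otimes \Cotor^{t,n}(M).$$
Here the second factor is concentrated in degree $n$, so this module is an $n$--fold suspension. The filtration is finite in each internal degree, and therefore $H^t(F^{m+1})=0$ for $t \leq s$. Furthermore, Lemma~\ref{vanishing lem} gives
\begin{equation} \label{truncation}
\Ext^*(N,F^0/F^n)=0 \quad \text{for } N \in \Nil_n.
\end{equation}
Taking $n=m+1$, we conclude that $d_s(M) \leq m$.

Now suppose that $m \geq 0$, and let $t \leq s$ be least with $\Cotor^{t,m}(M) \neq 0$. The long exact sequence for $F^{m+1} \subseteq F^m$ shows that $H^j(F^m)=0$ for $j<t$. It also shows that $N=H^t(F^m)$ embeds in $H \otimes \Cotor^{t,m}(M)$, by a map that is onto in internal degree $m$. So $N$ is a nonzero object of $\Nil_m$. By \eqref{truncation},
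$$\Ext^t(N,M)=\Ext^t(N,F^m)=\Hom(N,N) \neq 0,$$
and thus $d_s(M) \geq m$.
\end{proof}

\section{Modules with a coaction of the center} \label{comodule section}

Fix $G$, and write $R=H^*(G)$, $C=C(G)$, $c=c(G)$, and $H=H^*(C)$. Restriction $R \ra H$ is a map of $H$--comodules. Let $K$ be its image and $I$ its kernel, and choose a Duflot subalgebra $A$, so that $R=A \oplus I$.

Let $\M$ be the abelian category of nonnegatively graded $R$--modules $M$ that are finitely generated over $A$ and have a coaction $\Delta:M \ra H \otimes M$ with $\Delta(xm)=\Delta(x)\Delta(m)$. Let $\tau(M)$ be the top degree of $Q_AM$, or $-\infty$ if $M=0$. The following is a variant of the freeness arguments in \cite{bh} and \cite[Lem.~5.2]{k1}.

\begin{lem} \label{series lem}
Each $M \in \M$ has a finite composition series, with factors of the form $\Sigma^nK$. It is free over $A$, and the integers $n$ that occur are the degrees of a basis of $Q_AM$. In particular, $Q_A$ is exact on $\M$.
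\end{lem}

\begin{proof}
In any comodule, an element of lowest degree is primitive. The only primitives of $K \subseteq H$ are the scalars, so $K$ is simple in $\M$. Conversely, let $S$ be simple. The subobject $IS$ is proper, hence zero. An element of $S$ of lowest degree $n$ therefore defines a nonzero morphism $\Sigma^nK \ra S$, which must be an isomorphism.

A nonzero $M$ is Noetherian, so it has a subobject $M'$ with simple quotient $\Sigma^nK$. This quotient is $A$--free, so $M \simeq M' \oplus \Sigma^nA$ as $A$--modules. Now induct on $\dim Q_AM$.
\end{proof}

\begin{lem} \label{bounds lem}
Let $M \in \M$.

\noindent{\bf (a)} $H^q_{\m}(M)=0$ for $q \neq c$, and $H^c_{\m}(M)$ has top degree $\tau(M)-e(G)-c$.

\noindent{\bf (b)} $\Cotor^{t,n}(M)=0$ for $n>\tau(M)+h_t(G)$.

\noindent{\bf (c)} If $a(G)>0$, then $\Cotor^{t,h_t(G)}(K) \neq 0$ for all $t$.
\end{lem}

\begin{proof}
By Lemma~\ref{series lem} and long exact sequences, we may take $M=K$. It is clear from \eqref{K form} that $K$ is Cohen--Macaulay of dimension $c$, and that $H^c_{\m}(K)$ has top degree $-\sum a_i=-e(G)-c$. This proves (a).

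Next, $\Cotor(K)$ is dual to $\Tor^{H^{\vee}}(\F_p,K^{\vee})$. The dual algebra $H^{\vee}$ is a tensor product of algebras $\F_p[z]/(z^{\ell})$. When $p=2$, the generators $z$ are dual to the $x_i^{2^k}$, and $\ell=2$. When $p$ is odd, they are dual to the $x_i$, with $\ell=2$, and to the $y_i^{p^k}$, with $\ell=p$. The quotient $K^{\vee}$ is obtained by killing those $z$ whose corresponding monomial is not in $K$.

By the K\"unneth theorem, $\Tor$ is a tensor product with one factor for each killed generator $z$. This factor is one dimensional in each homological degree. It has internal degree $k\ell|z|$ in homological degree $2k$, and $k\ell|z|+|z|$ in homological degree $2k+1$. Every killed generator satisfies $|z| \leq h(G)$ and $\ell|z| \leq a(G)$. If $a(G)>0$, both are equalities for a killed generator of largest degree. This proves (c). Finally, $2h(G) \leq a(G)$ implies that $h_t+h_{t'} \leq h_{t+t'}$, and (b) follows.
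\end{proof}

\section{The complex of commuting elements} \label{complex section}

We keep the notation of the last section and study $D=D(G)$. For $k \geq 1$, $D^k$ is a finite product of algebras $H^*(C_G(V))$, with $V$ generated by the entries of a tuple. Since $V \not\leq C$, each of these centralizers is a proper subgroup with $c(C_G(V))>c$.

\subsection{The cohomology of $D$}

\begin{lem}
Each $\HH^j$ is an object of $\M$.
\end{lem}

\begin{proof}
Put $M=\HH^j$. This is a finitely generated $R$--module with a compatible coaction. As $R=A \oplus I$, it suffices to show that a power of $I$ annihilates $M$.

By (U3) and exactness, $T_VM=\prod_{\rho}M_{\rho}$, where $M_{\rho}$ is the $j$th cohomology of the complex $H^*_{C_G(\rho)}(X_{\bullet}^{\rho})$. Suppose that $\rho(V)$ contains an element $u \notin C$. Inserting $u$ at the front of a tuple defines $C_G(\rho)$--maps $X_k^{\rho} \ra X_{k+1}^{\rho}$, and these induce a contracting homotopy. So $M_{\rho}=0$ unless $\rho(V) \leq C$.

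If $\rho(V) \leq C$, then $R \ra H^*(V) \otimes H^*(C_G(\rho))$ carries $I$ into $H^*(V) \otimes H^{>0}(C_G(\rho))$. It follows that, for all $d$ and $V$, the submodule $I^{d+1}M$ lies in the kernel of
$$ M \ra H^*(V) \otimes (T_VM)^{\leq d}.$$
Let $N \in \U$ be the intersection of these kernels over all $V$. By adjointness, the inclusion $T_VN \ra T_VM$ is zero in degrees $\leq d$. So $N \in \Nil_{d+1}$ by (U1). By (U4), $N=0$ for large $d$.
\end{proof}

\begin{prop} \label{tau prop}
If $G$ is not $p$--central, then $\tau(\HH^j)<e(G)$ for all $j$.
\end{prop}

\begin{proof}
For $j=0$ this is the inequality $e'(G)<e(G)$ of \cite[Thm.~2.22]{k2}. So let $j \geq 1$.

Tensor $D$ with the \v{C}ech complex that computes local cohomology over $R$. This gives a first quadrant double complex, with total cohomology $\mathbb H^*$, say. By Lemma~\ref{bounds lem}(a), one of its spectral sequences collapses, and gives $\mathbb H^{c+j}=H^c_{\m}(\HH^j)$. The other filters $\mathbb H^{c+j}$ by subquotients of the modules $H^q_{\m}(D^k)$ with $q+k=c+j$.

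We claim that only terms with $q>c$ contribute. If $k=0$, then $q=c+j$. If $k \geq 1$, then $D^k$ has depth greater than $c$, by Duflot's theorem \cite{duflot} that the depth of $H^*(L)$ is at least $c(L)$. This proves the claim.

By Symonds' theorem, applied to each factor of $D^k$, the module $H^q_{\m}(D^k)$ vanishes above degree $-q$. Thus $H^c_{\m}(\HH^j)$ vanishes above degree $-c-1$. Lemma~\ref{bounds lem}(a) now gives $\tau(\HH^j) \leq e(G)-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{es thm}}

There is a spectral sequence
$$\Cotor^{t,n}(\HH^j) \Rightarrow \Cotor^{t+j,n}(D).$$
By Lemma~\ref{bounds lem}(b), it follows that
$$ e_s(G) \leq \max\big(\{\tau(\HH^j)+h_t(G) \mid j+t \leq s\} \cup \{-1\}\big).$$
Together with Proposition~\ref{tau prop}, this proves both parts of (b).

Now let $G$ be $p$--central, so that $D$ is just $R$, and put $e=e(G)$. By a theorem of Benson and Carlson \cite{bc}, in the form \cite[Thm.~7.4]{k1}, $Q_AR$ is a Poincar\'e duality algebra with top degree $e$. Thus $e_s(G) \leq e+h_s(G)$. If $a(G)=0$, the right side is $0$, and equality holds because $1 \in R$ is primitive.

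So assume that $a(G)>0$. Choose a simple subobject $\Sigma^nK \subseteq R$, with quotient $R'$. Its generator is nonzero in $Q_AR$, by Lemma~\ref{series lem}. It is annihilated by $I$, so it spans the socle of $Q_AR$. Hence $n=e$ and $\tau(R')<e$. Consider the exact sequence
$$ \Cotor^{s-1}(R') \ra \Cotor^s(\Sigma^eK) \ra \Cotor^s(R)$$
in internal degree $e+h_s(G)$. By Lemma~\ref{bounds lem}, the first group is zero and the second is not. This proves (a). \qed

\subsection{Proof of Theorem~\ref{formula thm}}

We now know that $e_s(G)$ is finite, so $d_s(D)=e_s(G)$ by Proposition~\ref{cotor prop}. Let $d'$ be the maximum of $d_s(C_G(V))$ over $V \not\leq C$, or $-1$ if there is no such $V$.

Let $d \geq d'$ and $N \in \Nil_{d+1}$. Then $\Ext^t(N,D^k)=0$ for $t \leq s$ and $k \geq 1$. So the subcomplex $D^{\geq 1}$ has $\Ext^t(N,D^{\geq 1})=0$ for $t \leq s+1$. Since $D/D^{\geq 1}=R$, we get
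$$ \Ext^t(N,D) \simeq \Ext^t(N,R) \quad \text{for } t \leq s.$$
This shows that $\max\{d',d_s(G)\}=\max\{d',e_s(G)\}$. By Lemma~\ref{centralizer lem}, the left side is $d_s(G)$.

The theorem follows by induction on $|G|$, because the centralizer in $C_G(V)$ of an elementary abelian subgroup $U$ is $C_G(UV)$. \qed

\section{$p$--groups and their subgroups} \label{p group section}

\subsection{The type in invariant terms}

Let $S(C)$ be $H^*(C)$ if $p=2$, and $H^*(C)$ modulo nilpotents if $p$ is odd. In both cases, this is naturally the ring of polynomials on the vector space $C$. For $f \in S(C)$ and $z \in C$, we can form $f(w+tz) \in S(C)[t]$, where $w$ is the variable point of $C$.

With $C=C(G)$ and $j \geq -1$, let $N_j(G)$ be the set of $z \in C$ such that
$$ f(w+tz) \in S(C)[t^{p^{j+1}}] \quad \text{for all $f$ in the image of } H^*(G) \ra S(C).$$
Use the notation of \eqref{K form}, with $j_i=0$ for $i>b$ when $p$ is odd. Then $N_j(G)$ is the common kernel of those $x_i$ with $j_i \leq j$. So $C=N_{-1} \supseteq N_0 \supseteq \cdots$ is a filtration by subspaces, and
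$$ \nu(G) := \sum_{j \geq 0}(p-1)p^j \dim N_j(G) = \sum_{i=1}^c (p^{j_i}-1).$$
Let $B(G) \leq C$ be the common kernel of the restrictions of all homomorphisms $G \ra \Z/p$. Then
\begin{equation} \label{e formula}
e(G) = \begin{cases} \nu(G) & \text{if } p=2, \\ 2\nu(G)+\dim B(G) & \text{if $p$ is odd.} \end{cases}
\end{equation}
Furthermore, $a(G)$ is a nondecreasing function of the set of those among $B(G)$, $N_0(G)$, $N_1(G), \dots$ that are nonzero.

\subsection{Subgroups of index $p$}

As in \cite{k2}, we reduce Theorem~\ref{monotone thm} to a question about $\Z/p$--invariants.

\begin{prop} \label{index p prop}
Let $Q$ have index $p$ in a $p$--group $P$, and let $g \in P \setminus Q$. Let $\delta=g-1$ act on $E=C(Q)$, and put $W=\ker \delta \cap \im \delta$. Then
$$ a(P) \geq a(Q) \quad \text{and} \quad e(P) \geq e(Q)+(p-1)\dim W.$$
\end{prop}

\begin{proof}
If $C(P) \not\leq Q$, then $P=Q \times \Z/p$. In this case $\delta=0$, and the type of $P$ is that of $Q$ followed by a $1$, so there is nothing to prove. We can thus assume that $C=C(P)$ equals $\ker \delta$.

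Write $N_j=N_j(Q)$. The subspaces $N_j$ and $B(Q)$ are stable under $g$. Directly from the definitions,
\begin{equation} \label{easy inclusions}
N_j \cap C \subseteq N_j(P) \quad \text{and} \quad B(Q) \cap C \subseteq B(P).
\end{equation}
A nonzero $g$--stable subspace has nonzero fixed points, so $a(P) \geq a(Q)$.

The key step is to show that
\begin{equation} \label{key inclusion}
N_{j-1} \cap W \subseteq N_j(P) \quad \text{for } j \geq 0.
\end{equation}
Let $z=\delta v$ lie in the left side, and let $F \in S(E)$ be the image of a class in $H^*(P)$. Put $q=p^j$, and let $w$ be the variable point of $C$. Since $z \in N_{j-1}$, we have
$$ F(w+tz+yv)=\psi(t^q,y) \quad \text{for some } \psi \in S(C)[T,y].$$
Now $F$ is $g$--invariant, and $g(w+tz+yv)=w+(t+y)z+yv$. Hence $\psi(T+y^q,y)=\psi(T,y)$. Subtract the two sides, divide by $y^q$, and set $y=0$. The result is that $\frac{\partial \psi}{\partial T}(T,0)=0$. Thus $\psi(T,0)$ is a polynomial in $T^p$, and $F(w+tz)$ is a polynomial in $t^{pq}$. This proves \eqref{key inclusion}.

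It remains to count dimensions. Let $N \subseteq E$ be $g$--stable. Since $\delta^p=0$, the space $\delta N$ is killed by $\delta^{p-1}$, and the kernel of $\delta$ on it lies in $N \cap W$. So $\dim \delta N \leq (p-1)\dim(N \cap W)$, that is,
\begin{equation} \label{fixed count}
\dim(N \cap C) \geq \dim N-(p-1)\dim(N \cap W).
\end{equation}
Put $w_j=\dim(N_j \cap W)$. The subspaces of $N_j(P)$ found in \eqref{easy inclusions} and \eqref{key inclusion} intersect in $N_j \cap W$. Therefore
$$ \dim N_j(P) \geq \dim(N_j \cap C)+w_{j-1}-w_j \geq \dim N_j+w_{j-1}-pw_j.$$
Multiply by $(p-1)p^j$ and sum over $j \geq 0$. The correction terms telescope, leaving
$$\nu(P) \geq \nu(Q)+(p-1)\dim W.$$
By \eqref{easy inclusions} and \eqref{fixed count}, we also have $\dim B(P) \geq \dim B(Q)-(p-1)\dim W$. The proposition now follows from \eqref{e formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{monotone thm}]
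Choose a chain $Q=Q_0<\dots<Q_k=P$ with all indices $p$, and apply the proposition at each step. This gives the two inequalities. If $e(Q)=e(P)$, then $W=0$ at each step. Since $\delta$ is nilpotent, this forces $\delta=0$, and so $C(Q_i) \leq C(Q_{i+1})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main thm}}

By Lemma~\ref{centralizer lem} and Theorem~\ref{formula thm}, we have $d_s(G) \leq d_s(P)=e_s(Q)$ for some $Q=C_P(V)$. By Theorems~\ref{es thm} and~\ref{monotone thm},
$$ e_s(Q) \leq e(Q)+h_s(Q) \leq e(P)+h_s(P).$$

Suppose that $d_s(G)=e(P)+h_s(P)$. Then equality holds throughout, so $Q$ is $p$--central and $C(Q) \leq C(P)$. In particular $V \leq C(P)$. Hence $Q=P$, and $P$ is $p$--central.

Conversely, suppose that $P$ is $p$--central. Put $V=C(P)$ and $L=C_G(V)$. As $V$ has rank $r(G)$, the group $L$ is $p$--central with $C(L)=V$. Also $P \leq L$, and the double coset formula gives
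$$\operatorname{res}^L_V \operatorname{tr}_P^L=[L:P]\operatorname{res}^P_V.$$
So $H^*(L)$ and $H^*(P)$ have the same image in $H^*(V)$, and the two groups have the same type. By Theorems~\ref{formula thm} and~\ref{es thm}(a), $d_s(G) \geq e_s(L)=e(P)+h_s(P)$. \qed

\begin{proof}[Proof of Corollary~\ref{rep cor}]
Let $C=C(P)$ have rank $c$. A faithful representation has $c$ irreducible constituents whose central characters restrict to a basis of the character group of $C$. Their dimensions $n_i$ are powers of $p$, with $\sum n_i \leq n$. Their top Chern classes restrict to $u_i^{n_i} \in H^*(C)$, where the $u_i$ form a basis of $\beta H^1(C)$.

Now $e(P)$ is the top degree of $H^*(C) \otimes_{H^*(P)} \F_p$, which is a quotient of $H^*(C)/(u_1^{n_1},\dots,u_c^{n_c})$. So $e(P) \leq \sum (2n_i-1) \leq 2n-c$. The image of restriction contains the $(\max n_i)$th power of every element of $\beta H^1(C)$, so $a(P) \leq 2n$. Thus $h_s(P) \leq s\,a(P)/2 \leq sn$.
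\end{proof}

\section{Local cohomology on the diagonal} \label{regularity section}

Fix $i \geq 1$. For a finite $G$--set $X$, let
$$ \Theta(X) = H^{i,-i}_{\m}(H^*(G;\F_p[X])).$$
This is a \emph{covariant} functor of $X$ that takes disjoint unions to sums. We have $\Theta(G/L)=H^{i,-i}_{\m}(H^*(L))$, and the maps induced by inclusions of subgroups are transfers. Our goal is to compute $\Theta(G/G)$.

\subsection{Subgroups with large center}

For a finite dimensional $\F_p[G]$--module $M$, Greenlees \cite{greenlees} constructed a natural spectral sequence
$$ E_2^{q,n}=H^{q,n}_{\m}(H^*(G;M)) \Rightarrow H_{-q-n}(G;M),$$
with $d_k$ of bidegree $(k,1-k)$. The next proof follows arguments in \cite{b1} and \cite[proof of Thm.~2.22]{k2}.

\begin{lem} \label{corner lem}
Let $L \leq G$ have $c(L) \geq i-1$. If $r(L) \neq i$, then $\Theta(G/L)=0$. If $r(L)=i$, then $\Theta(G/L)$ has a basis consisting of one element $\theta$. These elements can be chosen so that every $G$--map between two such orbits sends $\theta$ to $\theta$.
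\end{lem}

\begin{proof}
Take $M=\F_p[G/L]$. Then $H_0(G;M)=\F_p$, and maps of orbits induce the identity on this group. It has a natural decreasing filtration with $F^q/F^{q+1}=E_{\infty}^{q,-q}$.

Let $r=r(L)$. As $H^*(L)$ has Krull dimension $r$, we have $F^{r+1}=0$. Choose $V \leq L$ of rank $r$. The spectral sequence for $\F_p[G/V]$ is concentrated in the column $q=r$, so naturality for $G/V \ra G/L$ gives $F^r=\F_p$. Thus $E_{\infty}^{i,-i}$ is zero if $r \neq i$, and is naturally $H_0(G;M)$ if $r=i$.

Differentials leaving $E^{i,-i}_k$ have zero target, by Symonds' theorem. Those entering it start in a column $q \leq i-2$, which is zero by Duflot's theorem. So $\Theta(G/L)=E_{\infty}^{i,-i}$.
\end{proof}

\subsection{A presentation by transfers}

Let $Y_m=\coprod_U G/C_G(U)$, where $U$ runs over representatives of the conjugacy classes of rank $m$. Let $J_m \subseteq H^*(G)$ be the image of the transfer from $H^*(G;\F_p[Y_m])$. Carlson proved that $H^*(G)/J_m$ has Krull dimension less than $m$ \cite[Cor.~2.2]{carlson}. (For $m=0$ the quotient is zero, and for $m>r(G)$ this is Quillen's theorem.) We combine this with the complex used in Dress induction \cite{dress}.

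\begin{lem} \label{presentation lem}
{\bf (a)} $\Theta(Y_i) \ra \Theta(G/G)$ is onto.

\noindent{\bf (b)} For $Y=Y_{i-1}$, with projections $\pi_1,\pi_2: Y \times Y \ra Y$, the sequence
$$ \Theta(Y \times Y) \xrightarrow{\pi_{2*}-\pi_{1*}} \Theta(Y) \ra \Theta(G/G) \ra 0$$
is exact.
\end{lem}

\begin{proof}
Let $m$ be $i$ or $i-1$, and put $M_k=H^*(G;\F_p[Y_m]^{\otimes k})$ for $k \geq 0$. The alternating sums of projections make $M_{\bullet}$ a chain complex, with cycles $Z_k$ and boundaries $B_k$, say. Note that $Z_0=M_0=H^*(G)$.

For $y \in M_1$ and $z \in M_k$, the cup product satisfies
$$\partial(y \cup z)=\partial(y)z-y \cup \partial z.$$
So $J_m=\partial M_1$ annihilates $Z_k/B_k$, and $H^q_{\m}(Z_k/B_k)=0$ for $q \geq m$. Consequently, for $q \geq i$, the map $H^q_{\m}(B_k) \ra H^q_{\m}(Z_k)$ is onto, and it is an isomorphism if $m=i-1$.

From $0 \ra Z_{k+1} \ra M_{k+1} \ra B_k \ra 0$ we have exact sequences
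$$ H^{q,-i}_{\m}(Z_{k+1}) \ra H^{q,-i}_{\m}(M_{k+1}) \ra H^{q,-i}_{\m}(B_k) \ra H^{q+1,-i}_{\m}(Z_{k+1}).$$
For $q>i$, the second group is zero by Symonds' theorem, as $M_{k+1}$ is a sum of cohomology rings of subgroups. All these groups vanish for $q>r(G)$. Downward induction on $q$ therefore shows that $H^{q,-i}_{\m}(Z_k)=0$ for all $q>i$ and all $k$.

Taking $q=i$, we deduce that $H^{i,-i}_{\m}(M_{k+1}) \ra H^{i,-i}_{\m}(Z_k)$ is onto for all $k$. The case $k=0$ gives (a), and the surjectivity in (b).

When $m=i-1$, we have $H^{i,-i}_{\m}(B_0)=\Theta(G/G)$. So the kernel of $\Theta(Y) \ra \Theta(G/G)$ is the image of $H^{i,-i}_{\m}(Z_1)$. By the case $k=1$, this is the image of $\Theta(Y \times Y)$.
\end{proof}

\begin{cor} \label{span cor}
For any finite $G$--set $X$, the space $\Theta(X)$ is spanned by the images of $\theta \in \Theta(G/V)$ under the $G$--maps $G/V \ra X$ with $V$ of rank $i$.
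\end{cor}

\begin{proof}
We may take $X=G/L$. Part (a) of the lemma, for the group $L$, shows that $\Theta(X)$ is spanned by the images of the spaces $\Theta(G/C_L(V))$, with $V \leq L$ of rank $i$. By Lemma~\ref{corner lem}, each $\Theta(G/V) \ra \Theta(G/C_L(V))$ is onto.
\end{proof}

\subsection{Proof of Theorem~\ref{diagonal thm}}

In this proof, $U$ and $U'$ have rank $i-1$, and $V$ has rank $i$. Let $Y=Y_{i-1}$.

By Lemma~\ref{corner lem}, $\Theta(Y)$ has one basis element $[U]$ for each conjugacy class with $r(C_G(U))=i$. Put $[U]=0$ for all other $U$. A $G$--map $G/V \ra Y \times Y$ determines a pair $U,U'$ of subgroups centralized by $V$, and every such pair arises in this way. The resulting image of $\theta$ in $\Theta(Y)$ is $[U']-[U]$.

By Lemma~\ref{presentation lem}(b) and Corollary~\ref{span cor}, the dual of $\Theta(G/G)$ is therefore the space of conjugation invariant $\F_p$--valued functions $\phi(U)$ such that
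\begin{enumerate}
\item $\phi(U)=0$ unless $r(C_G(U))=i$;
\item $\phi(U)=\phi(U')$ whenever some $V$ centralizes both $U$ and $U'$.
\end{enumerate}
We identify this with the space of functions $\psi$ on the vertices of $\Gamma_i(G)$ that are constant on components and vanish on nonmaximal subgroups. The dimension of the latter space is the number of closed components.

Given $\phi$, put $\psi(V)=\phi(U)$ for any $U<V$. By (2), this is well defined and constant on components. By (1), it vanishes when $V$ is not maximal. If $r(C_G(U))=i$, then $U$ lies in some $V$, so $\psi$ determines $\phi$.

Given $\psi$, put $\phi(U)=\psi(V)$ for any $V>U$, and $\phi(U)=0$ if there is no such $V$. If $r(C_G(U))<i$, there is no such $V$. If $r(C_G(U))>i$, then $U$ lies in a nonmaximal $V$. So (1) holds. For (2), it suffices to show that $\phi(U)=\psi(V)$ whenever $V$ centralizes $U$. This is clear if $U<V$. Otherwise $UV$ is elementary abelian of rank greater than $i$, and both sides are zero. \qed

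\section{Examples} \label{ex section}

The first two examples prove Corollary~\ref{counter cor}. Both use the following observation. Let $V$ have rank $i$, and suppose that $V$ contains every element of order $p$ in $C_G(U)$, for each $U<V$ of index $p$. Then $V$ is maximal, and its class is an isolated vertex of $\Gamma_i(G)$. So $H^{i,-i}_{\m}(H^*(G)) \neq 0$.

\begin{ex}
Let $L \subset \F_{p^3}$ be a two dimensional $\F_p$--subspace. Let $G$ be the group of order $p^8$ consisting of the matrices
$$ \begin{pmatrix} 1 & x & z \\ 0 & 1 & y \\ 0 & 0 & 1 \end{pmatrix}, \qquad x \in L, \quad y,z \in \F_{p^3}.$$
Two such matrices commute exactly when $xy'=x'y$. The subgroup $x=0$ is elementary abelian of rank 6, and the subgroup $V$ defined by $y=0$ is elementary abelian of rank 5.

Every subgroup of index $p$ in $V$ contains an element with $x \neq 0$, and the centralizer of such an element is $V$. Thus $H^{5,-5}_{\m}(H^*(G)) \neq 0$, although $r(G) \geq 6$.
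\end{ex}

\begin{ex}
Let $G=SL_n(\F_q)$, with $q=p^f$, $f \geq 2$, and $n \geq 4$. Let $V$ be the group of matrices $1+\sum_{j \geq 2} b_jE_{1j}$, which has rank $i=f(n-1)$. A subgroup $U$ of index $p$ has more than $q^{n-2}$ elements, so its vectors $(b_j)$ span $\F_q^{n-1}$ over $\F_q$.

Hence $C_G(U)$ consists of the matrices in $G$ that commute with all the $E_{1j}$, $j \geq 2$. These are scalar multiples of elements of $V$. So $H^{i,-i}_{\m}(H^*(G)) \neq 0$. But the unipotent radicals of maximal parabolic subgroups show that $r(G) \geq f\lfloor n^2/4 \rfloor>i$.
\end{ex}

\begin{ex} \label{SD ex}
Let $p=2$. The group $SD_{16}$ has type $[4]$ and is not $2$--central, so Theorem~\ref{main thm} gives $d_s(SD_{16}) \leq 2+2s$. The values computed in \cite[II.4.7]{hls} are $d_0=2$ and $d_1=4$.

The group $G=GL_2(\F_3)$ also has type $[4]$. Its cohomology is detected on elementary abelian subgroups, so $Cess^*(G)=0$. Its noncentral involutions have centralizer $(\Z/2)^2$. Theorems~\ref{formula thm} and~\ref{es thm} then give $d_1(G) \leq e(G)-1=2$. This too is the value found in \cite{hls}, so the second term in Theorem~\ref{es thm}(b) cannot be dropped.
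\end{ex}

\begin{ex}
The $2$--Sylow subgroup of $SU(3,4)$ is $2$--central of type $[8,8]$ \cite{k1}. So $d_s(SU(3,4))=14+4s$ for all $s$.

The $2$--Sylow subgroup $P$ of the Conway group $Co_3$ has $e(P)=7$ \cite{k2}, so $h(P) \leq 4$. It is not $2$--central. Hence $d_1(G) \leq 10$ for every $G$ with this Sylow subgroup.
\end{ex}

\begin{rem}
One row of \cite[Table~3]{k1} conflicts with Theorem~\ref{main thm}. It lists $d_0=e=3$ for the non $2$--central group $32\#46$, on the basis of a centralizer $Q_8 \times \Z/2$. That entry is a slip. The group is $(\Z/2)^3 \rtimes \Z/4$, and its subgroups of order 16 are $D_8 \times \Z/2$ and two copies of $(\Z/2)^2 \rtimes \Z/4$.
\end{rem}

\end{document}
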